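\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rig}{rig}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\FT}{FT}

\begin{document}

\title{\bf Wild rigid local systems and Fourier descent\\ in characteristic $p$}
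\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in every characteristic $p>0$ each irreducible rigid $\ell$-adic local system on an open subset of the projective line is obtained from the constant sheaf by rank one twists, M\"obius maps and Fourier transforms. This solves Katz's classification problem for wild local systems, whose solution was known when $p$ is large compared with the rank. The missing step is a lower bound for the Swan conductor of a tensor product. We obtain it by a descent resembling the one used for the strictly nilpotent elements of the Weyl algebra.
\end{abstract}

\noindent AMS classification numbers: primary 14F20; secondary 11S15, 11T23.

\setcounter{section}{-1}
\section{Introduction}

In the book \cite{K4} N.~Katz showed that the tame irreducible rigid local systems on the punctured projective line are built from those of rank one by twists and middle convolutions. He also raised the problem of treating arbitrary singularities (\cite{K4}, p.~10). For connections in characteristic zero the problem was solved by D.~Arinkin \cite{A}, after work of S.~Bloch and H.~Esnault \cite{BE}, and independently by P.~Deligne in a letter to Katz. Their argument carries over to $\ell$-adic sheaves in characteristic $p$ when $p$ is large compared with the rank. To my knowledge the general case has remained open. It is the case in which wild ramification no longer resembles the irregular singularities of a differential equation. The present paper removes the restriction on $p$. The argument has a parallel in the theory of the Weyl algebra, but no knowledge of that theory will be needed. I begin with the definitions.

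Let $k$ be an algebraically closed field of characteristic $p>0$ and let $\ell\neq p$ be a prime. A \emph{local system} is a lisse $\Ql$-sheaf $\cF$ on a dense open subset of $\PP^1_k$. We identify two of them if they agree on a smaller dense open subset, and we write $j$ for the inclusion of such a subset in $\PP^1$. At each point $s\in\PP^1$ the local system gives a representation $\cF_s$ of the inertia group, its \emph{local monodromy}. The \emph{index of rigidity} is
\[
\rig\cF=\chi(\PP^1,j_*\End\cF).
\]
For irreducible $\cF$ it equals $2-\dim H^1(\PP^1,j_*\End\cF)$, and $\cF$ is called \emph{rigid} if $\rig\cF=2$. By \cite{K4}, Theorem 5.0.2, and \cite{F}, this holds exactly when $\cF$ is determined up to isomorphism by its local monodromies. We will use only the definition.

Three invertible operations preserve irreducibility and the index: the \emph{twist} $\cF\mapsto\cF\otimes\cL$ by a local system of rank one, the pull-back by a \emph{M\"obius map}, and the \emph{Fourier transform} $\cF\mapsto\FT\cF$, which is recalled in section 1. Our main result says that they account for all rigid local systems.

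\begin{theorem}\label{tmain}
An irreducible local system, of any rank and in any characteristic $p>0$, is rigid if and only if it is obtained from the constant sheaf of rank one by finitely many twists, M\"obius maps and Fourier transforms.
\end{theorem}

We will deduce this from a statement about the Galois group $I$ of the field $k((z))$, in which no sheaves occur. As usual $\Sw$ denotes the Swan conductor.

\begin{theorem}\label{tlocal}
Let $m,d$ be coprime positive integers. Let $V,W$ be $\ell$-adic representations of $I$ all of whose slopes are equal to $m/d$. Then
\begin{equation}\label{eineq}
\Sw(V^\vee\otimes W)\ \ge\ \Bigl(1-\frac1d\Bigr)\,\frac md\,\dim V\dim W .
\end{equation}
\end{theorem}

For connections, \eqref{eineq} is proved by looking at leading terms. They come in groups of $d$ conjugates, so at most one difference in $d$ can cancel (\cite{A}, section 4). This is the step which fails when $p$ divides $d$. For example, if $V$ is irreducible and its dimension is a power of $p$, then the last ramification group acts on $V$ by scalars, and in $V^\vee\otimes V$ \emph{all} leading terms cancel. Theorem \ref{tlocal} says that the total loss of conductor still obeys the bound of characteristic zero.

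Let me outline the proof and its parallel in the Weyl algebra. In \cite{H} E.~Horozov, building on J.~Dixmier \cite{Dx}, classified the monic operators in the Weyl algebra that act nilpotently on a non-constant polynomial. He showed that the leading part of such an operator has the form $(Y^d-\lambda X)^a$. An elementary automorphism, followed by the exchange of $x$ and $\partial$, then lowers the order from $da$ to $a$, and one repeats the step until nothing is left to reduce. For sheaves the rank plays the role of the order and the Fourier transform exchanges $x$ and $\partial$. We have no leading polynomials to work with, so we apply a descent to the local problem itself. The loss of conductor is unchanged by a Fourier transform that replaces the slope $m/d$ by $m/(d-m)$. It cannot decrease under a tame induction, which replaces $m/d$ by $m/(nd)$. For a suitable $n$ the descent therefore ends at an integral slope, where the required bound is trivial.

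On the affine line the outcome is a close counterpart of the theorem of \cite{H}. The slope $1+1/d$ below corresponds to the leading part $(Y^d-\lambda X)^a$.

\begin{proposition}\label{pline}
Let $\cF$ be an irreducible lisse sheaf of rank $r$ on $\A^1$. Then $H^1(\A^1,\End\cF)=0$ if and only if
\begin{equation}\label{echain}
\cF\cong\cL_0\otimes\FT\bigl(\cL_1\otimes\FT(\cdots\FT(\cL_l)\cdots)\bigr),\qquad l\ge0,
\end{equation}
where the $\cL_i$ are lisse of rank one on $\A^1$ and each transform is applied to a sheaf all of whose slopes at $\infty$ exceed $1$. If this holds and $r>1$, then a twist of $\cF$ has the single slope $1+1/d$ at $\infty$, for a divisor $d\ge2$ of $r$.
\end{proposition}

Theorem \ref{tmain} also shows that every rigid local system occurs in a family of exponential sums in a bounded number of variables.

\begin{corollary}\label{csums}
Let $\cF$ be a rigid local system of rank $r$. There are an integer $n\le 2(r-1)$, an open subset $X\subset\A^1\times\A^n$ with first projection $\pi$, and a lisse sheaf $\cL$ of rank one on $X$, such that $\cF$ is a subquotient of $R^n\pi_!\cL$ over a dense open subset of $\A^1$.
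\end{corollary}

The passage from the local inequality to Theorem \ref{tmain} follows Arinkin \cite{A}; it is written out here because the setting is different. The local inequality also has predecessors. For local fields with finite residue field, C.~Bushnell and G.~Henniart \cite{BH} proved bounds of this type with the constant $1/2$. They used the local Langlands correspondence and the conductor formula of \cite{BHK}. I expect that \eqref{eineq} can be extracted from that formula, and I claim no priority for it over such fields. What is new, as far as I know, is the proof by descent, which works over every $k$, and the resulting classification.

Section 1 collects the published results that we need. All proofs are given in section 2.

\section{Preliminaries on ramification and the Fourier transform}

Representations of $I$ are continuous and finite-dimensional over $\Ql$, and $\one$ is the trivial one. A local coordinate identifies the inertia group of any point of $\PP^1$ with $I$. We write $\End V=V^\vee\otimes V$, and $\End_IV$ for its invariants.

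We first recall the facts on slopes from \cite{K2}, Chapter 1. Let $I^u$, $u>0$, be the ramification groups in the upper numbering, and let $I^{u+}$ be the closure of $\bigcup_{v>u}I^v$. The wild inertia group $P=I^{0+}$ acts on any representation $V$ through a finite quotient. There is a decomposition $V=\bigoplus_{\lambda\ge0}V(\lambda)$, where $I^u$ acts trivially on $V(\lambda)$ for $u>\lambda$ and has no invariants in it for $0<u\le\lambda$. The $\lambda$ with $V(\lambda)\ne0$ are the \emph{slopes}. We call $V$ \emph{isoclinic} if it has a single slope; every indecomposable representation is isoclinic. The Swan conductor
\begin{equation}\label{eswan}
\Sw V=\sum_\lambda\lambda\dim V(\lambda)=\int_0^\infty\bigl(\dim V-\dim V^{I^u}\bigr)\,du
\end{equation}
is an integer. Hence the denominator of the slope of an isoclinic representation divides its dimension. The tensor product of isoclinic representations of different slopes is isoclinic of the larger slope. Put
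\[
\delta(V)=\dim V-\dim V^I+\Sw V,\qquad e(V)=\sum_{\lambda>1}(\lambda-1)\dim V(\lambda).
\]
In a short exact sequence $0\to V'\to V\to V''\to0$ the function $e$ is additive, while
\begin{equation}\label{esuper}
\delta(V)\ge\delta(V')+\delta(V'').
\end{equation}
The Grothendieck--Ogg--Shafarevich formula reads
\begin{equation}\label{egos}
\chi(\PP^1,j_*\cF)=2\rk\cF-\sum_{s\in\PP^1}\delta(\cF_s).
\end{equation}

Local data can be made global by the theorem of Katz and Gabber (\cite{K1}, sections 1.4 and 1.5).

\begin{theorem}\label{tkg}
Every representation of $I$ is the local monodromy at $\infty$ of a lisse sheaf on $\Gm$ which is tame at $0$. A character of $p$-power order is the local monodromy at $\infty$ of a lisse sheaf of rank one on $\A^1$.
\end{theorem}

Every character of $I$ is the product of a tame character and one of $p$-power order. Taking tensor products of sheaves of rank one, we get the following consequence.

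\begin{lemma}\label{lrankone}
Let $S\subset\A^1$ be finite, and let characters $\chi_s$ be given for $s\in S\cup\{\infty\}$. There is a lisse sheaf $\cL$ of rank one on $\A^1\setminus S$ such that $\cL_s\cong\chi_s$ for $s\in S$ and $\cL_\infty\otimes\chi_\infty^{-1}$ is tame.
\end{lemma}

Now fix a non-trivial additive character $\psi$ of $\mathbb F_p$, and let $\cE_a=\cL_\psi(ax)$, $a\in k$, be the Artin--Schreier sheaves. For $a\neq0$ the slope of $\cE_a$ at $\infty$ is $1$. Let $\cF$ be an irreducible local system which is not one of the $\cE_a$. Its Fourier transform $\FT\cF$ is the local system whose fibre at a general point $y$ is $H^1_c(\A^1,j_*\cF\otimes\cE_y)$. We use the following results of G.~Laumon (\cite{L}, sections 2.3--2.5; see also \cite{K3}, sections 7.3 and 7.4).

\begin{theorem}\label{tlaumon}
{\rm(i)} $\FT\cF$ is irreducible, it is not one of the $\cE_a$, and $\FT\FT\cF\cong[-1]^*\cF$.

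{\rm(ii)} There is an equivalence $\Phi_0$ from the category of all representations of $I$ onto the category of those with all slopes $<1$. It satisfies $\Phi_0(\one)\cong\one$ and
\[
\dim\Phi_0V=\dim V+\Sw V,\qquad \Sw\Phi_0V=\Sw V .
\]
There is a self-equivalence $\Phi_\infty$ of the category of representations with all slopes $>1$, and $\dim\Phi_\infty V=e(V)$.

{\rm(iii)} If $\cF_\infty^{>1}$ is the part of $\cF_\infty$ with slopes $>1$, then
\begin{equation}\label{ephase}
(\FT\cF)_\infty\cong\Phi_\infty(\cF_\infty^{>1})\oplus\bigoplus_{s\in\A^1}(\cE_s)_\infty\otimes\Phi_0(\cF_s/\cF_s^I).
\end{equation}
\end{theorem}

Counting dimensions in \eqref{ephase} gives
\begin{equation}\label{erank}
\rk\FT\cF=e(\cF_\infty)+\sum_{s\in\A^1}\delta(\cF_s).
\end{equation}
The first summand of \eqref{ephase} has slopes $>1$, the summand with $s=0$ has slopes $<1$, and the others have slope $1$. Applying \eqref{ephase} to $\FT\cF$ and using (i), we obtain:

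\begin{lemma}\label{linverse}
Put $\cG=\FT\cF$.

{\rm(i)} If all slopes of $\cF_\infty$ are $<1$, then $\cG$ is lisse on $\Gm$, the slopes of $\cG_\infty$ are $\le1$, and $\Phi_0(\cG_0/\cG_0^I)\cong[-1]^*\cF_\infty$.

{\rm(ii)} If all slopes of $\cF_\infty$ are $>1$, then $\cG$ is lisse on $\A^1$.
\end{lemma}

The next result is Theorem 3.0.2 of \cite{K4}. It makes no assumption on $p$, on the ramification, or on the value of the index.

\begin{theorem}\label{tkatz}
$\rig\FT\cF=\rig\cF$.
\end{theorem}

Finally we need one consequence of Serre's class field theory for $K=k((z))$. For a finite separable extension $M/K$, let $I_M\subset I$ be its absolute Galois group, and let $A_M=I_M^{\rm ab}$, with the upper numbering. Let $\psi_{M/K}$ be the Herbrand function.

\begin{theorem}\label{tserre}
Let $M/K$ be a finite Galois extension and $n\ge1$ an integer with $\Gal(M/K)^n=1$. Then $i=\psi_{M/K}(n)$ is an integer, $I_M^i=I^n$, $I_M^{i+}=I^{n+}$, and the natural map
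\[
A_M^i/A_M^{i+1}\longrightarrow A_K^n/A_K^{n+1}
\]
is an isomorphism.
\end{theorem}

The first assertions are standard properties of the upper numbering (\cite{S2}, Chapter IV). For the last one, \cite{S1} identifies $A_K$ with the fundamental group of the proalgebraic group of units $U_K$, compatibly with the filtrations and with the norm. The displayed map is therefore obtained by applying $\pi_1$ to the norm map $U_M^i/U_M^{i+1}\to U_K^n/U_K^{n+1}$. By \cite{S2}, Chapter V, \S6, Proposition 9, the latter is given by an additive polynomial of degree $|\Gal(M/K)^n|=1$, so it is an isomorphism.

\section{Proofs}

The central result is Theorem \ref{tlocal}, and we prove it first. We introduce a quantity $\Delta$ which measures the loss of conductor in a tensor product. Then we follow it through two moves, the Fourier transform and tame induction, which together bring the denominator of the slope down to $1$. After that we show that an integral slope can always be lowered by a twist. These two facts allow us to run the global descent on the rank.

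For isoclinic representations $V,W$ of the same slope $\rho>0$ put
\[
\Delta(V,W)=\rho\dim V\dim W-\Sw(V^\vee\otimes W),\qquad \Delta(V)=\Delta(V,V).
\]
For $u>\rho$ the group $I^u$ acts trivially on both, so \eqref{eswan} gives
\begin{equation}\label{eint}
\Delta(V,W)=\int_0^\rho\dim\Hom_{I^u}(V,W)\,du .
\end{equation}
Integrals of this kind were used by V.~Heiermann \cite{He}.

\begin{lemma}\label{lcs}
We have $\Delta(V,W)\le\Delta(V)^{1/2}\Delta(W)^{1/2}$. If $V_1,\dots,V_h$ are the composition factors of $V$, then $\Delta(V)^{1/2}\le\sum_i\Delta(V_i)^{1/2}$.
\end{lemma}

\begin{proof}
Each $I^u$ acts through a finite quotient, so the integrand in \eqref{eint} is the scalar product of two characters of a finite group. Hence $\Delta$ is a positive semi-definite symmetric bilinear form on the Grothendieck group of the representations of slope $\rho$. The two statements are the Cauchy--Schwarz and triangle inequalities for it.
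\end{proof}

The step of the local descent is the following.

\begin{lemma}\label{lfourier}
Let $m,d$ be positive integers and let $V$ be irreducible of slope $m/(d+m)$. There is an irreducible $W$ of slope $m/d$ with
\[
\Sw W=\Sw V,\qquad\Delta(W)=\Delta(V).
\]
\end{lemma}

\begin{proof}
Put $r=\dim V$ and $\sigma=\Sw V$. By Theorem \ref{tkg} there is a lisse sheaf $\cF$ on $\Gm$ with $\cF_\infty=V$ and with $T=\cF_0$ tame. We may twist $\cF$ by a sheaf of rank one on $\Gm$ which is tame at $0$ and $\infty$, because this changes neither the slope of $V$ nor $\End V$. A topological generator of $I/P$ has finitely many eigenvalues on $T$, so we can arrange that $T^I=0$.

The sheaf $\cF$ is irreducible because $V$ is. It is not one of the $\cE_a$, since its slope at $\infty$ lies strictly between $0$ and $1$. Let $\cG=\FT\cF$. By \eqref{ephase} we have $\cG_\infty\cong\Phi_0T$. This representation is tame of dimension $r$, so $\rk\cG=r$. As $\Phi_0$ is an equivalence, $\dim\End_I\cG_\infty=\dim\End_IT$. Therefore
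\begin{equation}\label{etame}
\delta(\End\cG_\infty)=\delta(\End\cF_0).
\end{equation}

By Lemma \ref{linverse}(i), $\cG$ is lisse on $\Gm$, and $W=\cG_0/\cG_0^I$ satisfies $\Phi_0W\cong[-1]^*V$. Thus $W$ is irreducible, with $\Sw W=\sigma$ and $\dim W=r-\sigma$. Its slope is $\sigma/(r-\sigma)=m/d$. This is positive, so the slope decomposition of $\cG_0$ is
\[
\cG_0\cong W\oplus\one^{\oplus\sigma}.
\]

Now compute both sides of $\rig\cF=\rig\cG$ by \eqref{egos}. The two sheaves have the same rank and are lisse on $\Gm$. In view of \eqref{etame} we get $\delta(\End V)=\delta(\End\cG_0)$, that is,
\[
r^2-1+\Sw\End V=r^2-(1+\sigma^2)+\Sw\End W+2\sigma^2 .
\]
So $\Sw\End V=\Sw\End W+\sigma^2$, and
\[
\Delta(V)=r\sigma-\Sw\End V=(r-\sigma)\sigma-\Sw\End W=\Delta(W).\qedhere
\]
\end{proof}

Lemma \ref{lfourier} does not change the class of the denominator modulo $m$. For that we need a second move.

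\begin{lemma}\label{lind}
Let $V$ be isoclinic of slope $\rho>0$ and let $n\geq1$ be prime to $p$. There is an isoclinic $\widetilde V$ of slope $\rho/n$ with
\[
\Sw\widetilde V=\Sw V,\qquad\Delta(\widetilde V)\ge\Delta(V).
\]
\end{lemma}

\begin{proof}
Regard $V$ as a representation of the Galois group $J$ of $k((z^{1/n}))$. This is a normal subgroup of index $n$ in $I$, and $I^u=J^{nu}$ for $u>0$. Put $\widetilde V=\Ind_J^IV$. Its restriction to $J$ is the sum of the $n$ conjugates $V^g$, $g\in I/J$, each isoclinic of slope $\rho$. So $\widetilde V$ is isoclinic of slope $\rho/n$ and dimension $n\dim V$, and $\Sw\widetilde V=\Sw V$. Keeping only the endomorphisms which preserve every $V^g$, we get
\[
\dim\End_{I^u}\widetilde V\ge n\dim\End_{J^{nu}}V .
\]
Integrate over $0<u\le\rho/n$ and use \eqref{eint}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tlocal}]
Fix $m$. For each positive integer $c$ consider the statement
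\[
(\mathrm S_c)\qquad \Delta(V)\le\frac{(\Sw V)^2}{m}\quad\text{for every isoclinic $V$ of slope $m/c$.}
\]
The statement $(\mathrm S_1)$ is true, because then $\Delta(V)\le m(\dim V)^2=(\Sw V)^2/m$.

Since $\Sw$ is additive, Lemma \ref{lcs} shows that it is enough to check $(\mathrm S_c)$ for irreducible $V$. Hence, by Lemma \ref{lfourier}, $(\mathrm S_c)$ implies $(\mathrm S_{c+m})$. So $(\mathrm S_c)$ holds whenever $c\equiv1\pmod m$.

As $d$ is prime to $m$, there is a positive integer $n$ with $nd\equiv1\pmod m$. We can take $n$ prime to $p$: this is automatic if $p$ divides $m$, and otherwise one of $n$, $n+m$ will do. Then $(\mathrm S_{nd})$ holds, and Lemma \ref{lind} gives $(\mathrm S_d)$.

Finally, for $V$ and $W$ of slope $\rho=m/d$, Lemma \ref{lcs} and $(\mathrm S_d)$ give
\[
\Delta(V,W)\le\frac{\Sw V\,\Sw W}{m}=\frac\rho d\,\dim V\dim W .
\]
This is \eqref{eineq}.
\end{proof}

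For $d=1$ the inequality \eqref{eineq} says nothing, so integral slopes have to be removed by twisting. The next lemma is familiar when the slope is prime to $p$, and I believe that specialists know it in general. We include a proof.

\begin{lemma}\label{ltwist}
Let $V$ be irreducible and suppose that its slope is a positive integer $n$. Then there is a character $\chi$ of $I$ such that $V\otimes\chi^{-1}$ has slope $<n$. Consequently, every irreducible representation of dimension $>1$ has a twist whose slope is not an integer.
\end{lemma}

\begin{proof}
The group $P$ acts on $V$ through a finite quotient, so there is a finite Galois extension $L/K$ such that $I_L\cap P$ acts trivially. The subgroup $I^{n+}\subset P$ also acts trivially. Replacing $I_L$ by $I_LI^{n+}$, we may assume that $\Gamma=\Gal(L/K)$ satisfies $\Gamma^{n+}=1$. Then $\Gamma^n$ is abelian, being the quotient of two consecutive ramification groups, and $I^n$ acts on $V$ through $\Gamma^n$. Choose a character $\chi_0$ of $\Gamma^n$ which occurs in $V$.

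Let $M$ be the fixed field of $\Gamma^n$. Then $\Gal(M/K)^n=1$, so Theorem \ref{tserre} applies. View $\chi_0$ as a character of $I_M$. It is trivial on $I_M^{i+}=I^{n+}$, so it gives a character of $A_M^i/A_M^{i+1}\cong A_K^n/A_K^{n+1}$. Extend this to a character $\chi$ of finite order of $A_K$. Then $\chi$ and $\chi_0$ agree on $I_M^i=I^n$. So the irreducible representation $V\otimes\chi^{-1}$ has a non-zero vector fixed by $I^n$, and its slope is $<n$.

Now let $U$ be irreducible with $\dim U>1$. The slopes of its twists are non-negative multiples of $1/\dim U$, so there is a least one. It is not $0$, because $I/P$ is abelian. It is not a positive integer, by what we have just proved.
\end{proof}

With Theorem \ref{tlocal} available, the estimates of \cite{A}, section 4, hold in every characteristic. For an irreducible $U$ and any $W$ put
\[
w(U,W)=\frac{\delta(U^\vee\otimes W)}{\dim U}.
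\]
This number does not change when $U$ and $W$ are twisted by the same character.

\begin{lemma}\label{lthree}
Let $U$ be irreducible and suppose that its slope $\rho$ is not an integer. For every representation $W$:

{\rm(i)} if $\rho>2$, then $w(U,W)\ge2\dim W$;

{\rm(ii)} if $\rho<2$, then $w(U,W)\ge\dim W+e(W)$.

\noindent In particular $w(U,W)\ge\dim W$ for every irreducible $U$ of dimension $>1$.
\end{lemma}

\begin{proof}
By \eqref{esuper} we may assume that $W$ is irreducible, of slope $\lambda$. If $\lambda\neq\rho$, then $U^\vee\otimes W$ is isoclinic of positive slope $\max(\lambda,\rho)$. So $w(U,W)=(1+\max(\lambda,\rho))\dim W$, and both claims are clear.

Let $\lambda=\rho=m/d$ in lowest terms, where $d\ge2$. Both $\dim U$ and $\dim W$ are at least $d$, and $\dim\Hom_I(U,W)\le1$. Theorem \ref{tlocal} therefore gives
\[
\frac{w(U,W)}{\dim W}\ge1+\beta,\qquad
\beta=\Bigl(1-\frac1d\Bigr)\frac md-\frac1{d^2}=\frac{m(d-1)-1}{d^2}\ge0 .
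\]
If $\rho>2$, then $m\ge2d+1$ and $\beta-1\ge(d-2)(d+1)/d^2\ge0$. If $\rho<2$, then $m\le2d-1$ and
\[
\beta-(\rho-1)=\frac{d^2-m-1}{d^2}\ge\frac{d-2}{d}\ge0 .
\]
This proves (i) and (ii). The last statement follows from them and Lemma \ref{ltwist}.
\end{proof}

We come to the step of the global descent.

\begin{lemma}\label{lstep}
Let $\cF$ be rigid of rank $r>1$. Then twists, M\"obius maps and at most two Fourier transforms turn $\cF$ into a rigid local system of rank $<r$.
\end{lemma}

\begin{proof}
The operations preserve rigidity by Theorem \ref{tkatz}, so only the rank concerns us. For each $s\in\PP^1$ choose a composition factor $U_s$ of $\cF_s$ for which $w_s=w(U_s,\cF_s)$ is least. Where $\cF$ is unramified, $U_s=\one$ and $w_s=0$. By \eqref{esuper} we have $\delta(\End\cF_s)\ge rw_s$. By \eqref{egos} and rigidity, $\sum_s\delta(\End\cF_s)=2r^2-2$. Hence
\begin{equation}\label{esum}
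\sum_{s\in\PP^1}w_s<2r .
\end{equation}
We consider two cases.

1) \emph{Some $U_s$ has dimension $>1$.} Move this point to $\infty$. By Lemma \ref{lthree}, $w_\infty\ge r$. Then \eqref{esum} gives $w_s<r$ for $s\ne\infty$, so all other $U_s$ are characters, again by Lemma \ref{lthree}. By Lemmas \ref{ltwist} and \ref{lrankone} there is a local system $\cL$ of rank one such that $\cL_s\cong U_s$ for all $s\in\A^1$, and such that the slope $\rho$ of $U=U_\infty\otimes\cL_\infty^{-1}$ is not an integer.

Put $\cG=\cF\otimes\cL^{-1}$. Then $\delta(\cG_s)=w_s$ for $s\in\A^1$, and $w(U,\cG_\infty)=w_\infty<2r$. Part (i) of Lemma \ref{lthree} forces $\rho<2$, and part (ii) then gives $e(\cG_\infty)\le w_\infty-r$. By \eqref{erank} and \eqref{esum},
\[
\rk\FT\cG\le\sum_{s\in\PP^1}w_s-r<r .
\]

2) \emph{All $U_s$ are characters.} Choose the coordinate so that $\cF$ is unramified at $\infty$. By Lemma \ref{lrankone} there is an $\cL$ of rank one, tame at $\infty$, with $\cL_s\cong U_s$ for all $s\in\A^1$. Put $\cG=\cF\otimes\cL^{-1}$. Then $\cG_\infty\cong\kappa^{\oplus r}$ for a tame character $\kappa$, and
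\[
N:=\sum_{s\in\A^1}\delta(\cG_s)=\sum_sw_s<2r .
\]
If $\kappa$ were trivial, \eqref{egos} would give $\chi(\PP^1,j_*\cG)=2r-N>0$. This is impossible, because $H^0$ and $H^2$ vanish for an irreducible $\cG$ of rank $>1$. So $\kappa\ne\one$.

The local system $\cH=\FT\cG$ has rank $N$ by \eqref{erank}. By Lemma \ref{linverse}(i) it is lisse on $\Gm$, it has $e(\cH_\infty)=0$, and $\cH_0/\cH_0^I\cong\eta^{\oplus r}$ for a tame character $\eta$. Here $\eta\neq\one$, since $\Phi_0(\one)\cong\one$. In particular $N\ge r>1$. The representation $\cH_0$ is tame, and a generator of $I/P$ acts by different scalars on $\cH_0^I$ and on the quotient. Therefore
\[
\cH_0\cong\one^{\oplus(N-r)}\oplus\eta^{\oplus r}.
\]
Twist $\cH$ by the tame sheaf of rank one on $\Gm$ with local monodromy $\eta^{-1}$ at $0$. The result $\cH'$ is lisse on $\Gm$, with $\delta(\cH'_0)=N-r$ and $e(\cH'_\infty)=0$. So $\rk\FT\cH'=N-r<r$.

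In both cases each Fourier transform was applied to an irreducible local system of rank $>1$, so it was defined.
\end{proof}

Now we can prove the remaining results of the Introduction.

\begin{proof}[Proof of Theorem \ref{tmain}]
The constant sheaf of rank one is rigid, and the three operations preserve irreducibility and the index. This proves one implication.

Conversely, let $\cF$ be rigid of rank $r$. Applying Lemma \ref{lstep} at most $r-1$ times we reach a local system of rank one, and a last twist makes it constant. The inverse of a twist or of a M\"obius map is an operation of the same kind. The inverse of $\FT$ is $[-1]^*\circ\FT$. Reversing the steps, we obtain $\cF$ from the constant sheaf, with at most $2(r-1)$ Fourier transforms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pline}]
Put $h(\cF)=\dim H^1(\A^1,\End\cF)$. The Euler characteristic of $\End\cF$ on $\A^1$ is
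\begin{equation}\label{eaff}
1-h(\cF)=r^2-\Sw\End\cF_\infty .
\end{equation}
Together with \eqref{egos} this gives
\begin{equation}\label{eh}
h(\cF)=1+\dim\End_I\cF_\infty-\rig\cF .
\end{equation}
Suppose that all slopes of $\cF_\infty$ exceed $1$. By Lemma \ref{linverse}(ii) and \eqref{ephase}, $\FT\cF$ is lisse on $\A^1$, and its local monodromy at $\infty$ is $\Phi_\infty\cF_\infty$, again with all slopes $>1$. So \eqref{eh} and Theorem \ref{tkatz} give $h(\FT\cF)=h(\cF)$. Twists by lisse sheaves of rank one on $\A^1$ also preserve $h$, and $h=0$ in rank one. Thus \eqref{echain} implies $h(\cF)=0$.

Conversely, let $h(\cF)=0$ and $r>1$. Since $\rig\cF\le2$, formula \eqref{eh} shows that $\cF_\infty$ has only scalar endomorphisms. So $\cF_\infty$ and all its twists are indecomposable, hence isoclinic. Twist $\cF$ by a lisse sheaf of rank one on $\A^1$ so that its slope $\rho$ at $\infty$ is least. The sheaf $\cF$ is irreducible and not constant, so $H^0_c$ and $H^2_c$ vanish, and $\chi_c(\A^1,\cF)=r-r\rho\le0$. Thus $\rho\ge1$.

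If $\rho$ were an integer, Lemma \ref{ltwist} applied to an irreducible subrepresentation of $\cF_\infty$, together with Lemma \ref{lrankone}, would give a twist of smaller slope. So $\rho=m/d$ in lowest terms, where $m>d\ge2$ and $d$ divides $r$. By Theorem \ref{tlocal} and \eqref{eaff},
\[
\frac{m(d-1)}{d^2}\,r^2\le\Sw\End\cF_\infty=r^2-1 .
\]
Hence $m(d-1)<d^2$, which forces $m=d+1$.

The sheaf $\cF'=[-1]^*\FT\cF$ is lisse on $\A^1$, its slopes at $\infty$ exceed $1$, and $h(\cF')=0$. Its rank is $e(\cF_\infty)=r/d$. Since $\cF\cong\FT\cF'$, induction on the rank gives \eqref{echain}.
\end{proof}

The constant in \eqref{eineq} cannot be improved for any $d$. Indeed, by Artin--Schreier--Witt theory there is a lisse sheaf of rank one on $\A^1$ with Swan conductor $d+1$ at $\infty$. Its Fourier transform $\cF$ has rank $d$ and $h(\cF)=0$. The representation $\cF_\infty$ is irreducible, and its slope is $1+1/d$ by \eqref{erank} applied to $\cF$. By \eqref{eaff} we have $\Sw\End\cF_\infty=d^2-1$, which is equality in \eqref{eineq}.

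\begin{proof}[Proof of Corollary \ref{csums}]
The constant sheaf has the stated property with $n=0$. Twists and M\"obius maps preserve the property, with the same $n$. By the count in the proof of Theorem \ref{tmain}, it remains to show that a Fourier transform preserves it with $n$ replaced by $n+1$.

Let $\cF$ be a subquotient of $R^n\pi_!\cL$ over a dense open $B\subset\A^1$. Shrink $B$ so that all $R^i\pi_!\cL$ are lisse on it, and replace $X$ by $\pi^{-1}(B)$. Let $q:B\times\A^1\to\A^1$ be the projection $(x,y)\mapsto y$. For a lisse sheaf $\cG$ on $B$ we have $H^0_c(B,\cG\otimes\cE_y)=0$ for all $y$, and $H^2_c(B,\cG\otimes\cE_y)=0$ for all but finitely many $y$. So
\[
\Theta(\cG)=R^1q_!\bigl(\cG\otimes\cL_\psi(xy)\bigr)
\]
is an exact functor from lisse sheaves on $B$ to local systems. For the same reason the Leray spectral sequence degenerates over a dense open set of values of $y$, and gives
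\[
\Theta(R^n\pi_!\cL)\cong R^{n+1}\pi'_!\bigl(\cL\otimes\cL_\psi(xy)\bigr),
\]
where $\pi':X\times\A^1\to\A^1$ is the projection to $y$. The restriction of $j_*\cF$ to $\A^1\setminus B$ has finite support, so $\FT\cF$ is a quotient of $\Theta(\cF)$. Hence it is a subquotient of the right-hand side. As $X\times\A^1$ is open in $\A^{n+2}$, this is the required presentation.
\end{proof}

\begin{small}
\begin{thebibliography}{BHK}

\bibitem[A]{A} D.~Arinkin, \emph{Rigid irregular connections on $\PP^1$}, Compos. Math. {\bf146} (2010), 1323--1338; arXiv:0808.0742.

\bibitem[BE]{BE} S.~Bloch, H.~Esnault, \emph{Local Fourier transforms and rigidity for $\mathcal D$-modules}, Asian J. Math. {\bf8} (2004), 587--605.

\bibitem[BH]{BH} C.~J.~Bushnell, G.~Henniart, \emph{Strong exponent bounds for the local Rankin--Selberg convolution}, Bull. Iranian Math. Soc. {\bf43} (2017), no.~4, 143--167.

\bibitem[BHK]{BHK} C.~J.~Bushnell, G.~Henniart, P.~C.~Kutzko, \emph{Local Rankin--Selberg convolutions for $GL_n$: explicit conductor formula}, J. Amer. Math. Soc. {\bf11} (1998), 703--730.

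\bibitem[Dx]{Dx} J.~Dixmier, \emph{Sur les alg\`ebres de Weyl}, Bull. Soc. Math. France {\bf96} (1968), 209--242.

\bibitem[F]{F} L.~Fu, \emph{Deformations and rigidity of $\ell$-adic sheaves}, Adv. Math. {\bf351} (2019), 947--966.

\bibitem[He]{He} V.~Heiermann, \emph{Sur l'espace des repr\'esentations irr\'eductibles du groupe de Galois d'un corps local}, C. R. Acad. Sci. Paris S\'er. I {\bf323} (1996), 571--576.

\bibitem[H]{H} E.~Horozov, \emph{Strictly nilpotent elements and bispectral operators in the Weyl algebra}, arXiv:math-ph/0206030.

\bibitem[K1]{K1} N.~M.~Katz, \emph{Local-to-global extensions of representations of fundamental groups}, Ann. Inst. Fourier {\bf36} (1986), no.~4, 69--106.

\bibitem[K2]{K2} N.~M.~Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Studies {\bf116}, Princeton, 1988.

\bibitem[K3]{K3} N.~M.~Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies {\bf124}, Princeton, 1990.

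\bibitem[K4]{K4} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies {\bf139}, Princeton, 1996.

\bibitem[L]{L} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES {\bf65} (1987), 131--210.

\bibitem[S1]{S1} J.-P.~Serre, \emph{Sur les corps locaux \`a corps r\'esiduel alg\'ebriquement clos}, Bull. Soc. Math. France {\bf89} (1961), 105--154.

\bibitem[S2]{S2} J.-P.~Serre, \emph{Local fields}, Graduate Texts in Math. {\bf67}, Springer, 1979.

\end{thebibliography}
\end{small}

\end{document}
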